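\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\G}{\mathbb G}
\newcommand{\cS}{\mathcal S}
\newcommand{\cX}{\mathcal X}
\newcommand{\cA}{\mathcal A}
\newcommand{\e}{\varepsilon}
\newcommand{\ov}{\overline v}
\newcommand{\uv}{\underline v}
\DeclareMathOperator{\dil}{dil}
\DeclareMathOperator{\osc}{osc}

\title{Gradient regularity for the inhomogeneous $\infty$-Laplace equation\\ in normed spaces and Heisenberg groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\G$ be $\R^m$, a Heisenberg group or, more generally, a M\'etivier group, with a smooth, strongly convex norm on its horizontal layer. We show that a function whose infinity-Laplacian is bounded in the viscosity sense has a H\"older continuous horizontal gradient. We also give an explicit infinity-harmonic function on the Engel group that is not differentiable.
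\end{abstract}

\section{Introduction}

\subsection{Infinity-Laplacian and games}

In the Tug-of-War game of Peres, Schramm, Sheffield and Wilson \cite{PSSW}, a fair coin decides at each step which of two players may move a token a short distance. The game can be played in any length space. In a Euclidean domain it leads, as the step size tends to zero, to the equation
\begin{equation}\label{game}
-2\Delta^N_\infty u=f,
\end{equation}
where $\Delta_\infty^Nu$ is the second derivative of $u$ in the direction of its gradient and $f$ is the running payoff. Atar and Budhiraja \cite{AB} found a stochastic differential game whose value is exactly the solution of \eqref{game}, when $f$ does not vanish. In both games the gradient tells the players where to pull. The description of nearly optimal trajectories in \cite[Section 5.2]{AB} assumes that $u$ is $C^2$, which fails in general: $|x_1|^{4/3}-|x_2|^{4/3}$ is a solution with $f=0$. Thus the first question about optimal play is whether the gradient exists and is continuous.

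For the Euclidean norm and $f=0$ the question, which goes back to Aronsson \cite{Ar}, is now settled. In the plane, Savin \cite{Sa} proved $C^1$ regularity, Evans and Savin \cite{ESa} proved $C^{1,\alpha}$, and Xu \cite{Xu} proved $C^{1,1/3}$. In higher dimensions, Evans and Smart \cite{ESm} proved differentiability, and a recent preprint of OpenAI \cite{OA} proves $C^{1,\alpha}$.

Much less is known when the set of allowed moves is changed. If it is the unit ball of another norm, continuity of the gradient is known in the plane \cite{WY}, and in higher dimensions only differentiability \cite{PMZ}. If the token may move only along a bracket-generating distribution, as in the Heisenberg group, then existence, uniqueness and Lipschitz continuity are known \cite{Bi,BC,Wa}. To our knowledge, even everywhere differentiability has been open there.

We prove $C^{1,\alpha}$ regularity in both settings, in all dimensions, and for every bounded $f$. We also show that the sub-Riemannian statement becomes false in step three.

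\subsection{Formulation and main results}

Let $m\ge2$, $k\ge0$, and let $[\cdot,\cdot]:\R^m\times\R^m\to\R^k$ be bilinear and skew-symmetric. Let $\G=\R^m\times\R^k$ with the product
\[
(x,z)(x',z')=\bigl(x+x',\,z+z'+\tfrac12[x,x']\bigr).
\]
We assume the M\'etivier condition
\begin{equation}\label{M}
[e,\cdot]:\R^m\to\R^k\quad\text{is onto for every }e\ne0 .
\end{equation}
This covers $\R^m$ (the case $k=0$), the Heisenberg groups and all groups of Heisenberg type. We write $x(h)$ for the first component of $h\in\G$, and identify $\xi\in\R^m$ with $(\xi,0)$.

Let $\|\cdot\|$ be a norm on $\R^m$ such that, away from the origin, $\|\cdot\|^2$ is smooth and has a positive definite Hessian. The dual norm $\|\cdot\|_*$ then has the same properties. For a covector $P\neq0$, let $e(P)$ be the unique vector with $\|e\|=1$ and $P\cdot e=\|P\|_*$.

A curve is horizontal if $\dot z=\frac12[x,\dot x]$, and its length is $\int\|\dot x\|$. The resulting distance $d$ is left-invariant, and homogeneous under $\dil_r(x,z)=(rx,r^2z)$. We write $d(h)=d(0,h)$, which is comparable to $|x|+|z|^{1/2}$. Open balls are denoted by $B_r(g)$, and $B_r=B_r(0)$.

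For $\psi\in C^2$, the horizontal gradient is given by $X\psi(g)\cdot\xi=\frac d{ds}\psi(g\cdot s\xi)|_{s=0}$, and the infinity-Laplacian by
\[
\Delta_\infty\psi(g)=\frac{d^2}{ds^2}\psi(g\cdot s\xi)\Big|_{s=0},\qquad \xi=\|X\psi(g)\|_*\,e(X\psi(g)),
\]
with $\xi=0$ if $X\psi(g)=0$. Where $X\psi\neq0$ we set $\Delta_\infty^N\psi=\Delta_\infty\psi/\|X\psi\|_*^2$.

\begin{definition}
For $\Omega\subset\G$ open and $\kappa\ge0$, let $\cS(\Omega,\kappa)$ be the set of $u\in C(\Omega)$ such that, for every $\psi\in C^2$, one has $\Delta_\infty\psi\ge-\kappa$ at local maxima of $u-\psi$ and $\Delta_\infty\psi\le\kappa$ at local minima. Members of $\cS(\Omega,0)$ are called infinity-harmonic.
\end{definition}

A function $u$ is differentiable at $g$ if $u(gh)=u(g)+P\cdot x(h)+o(d(h))$ for some $P$, which is then denoted by $Xu(g)$. Our main result is the following.

\begin{theorem}\label{main}
There are $\alpha>0$ and $C<\infty$, depending only on $\G$ and the norm, such that every bounded $u\in\cS(B_1,\kappa)$ is differentiable in $B_{1/2}$, and for $g,g'\in B_{1/2}$,
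\[
\|Xu(g)\|_*\le CM,\qquad \|Xu(g)-Xu(g')\|_*\le CM\,d(g,g')^\alpha,\qquad M=\osc_{B_1}u+\kappa^{1/3}.
\]
\end{theorem}

\begin{corollary}\label{cor}
\textup{(i)} If $f$ is bounded and continuous, every viscosity solution of \eqref{game} in an open subset of $\G$ has a locally H\"older continuous horizontal gradient.

\textup{(ii)} An infinity-harmonic function on $\G$ with growth $o(d^{1+\alpha})$ has the form $b+P\cdot x$.
\end{corollary}

The Engel group is the Carnot group of step three modeled on $\R^4$, with orthonormal left-invariant fields
\[
X_1=\partial_1,\qquad X_2=\partial_2+x_1\partial_3+\tfrac12x_1^2\partial_4,
\]
and dilations $(rx_1,rx_2,r^2x_3,r^3x_4)$. Its infinity-Laplacian is $\sum_{i,j}X_i\psi\,X_j\psi\,X_iX_j\psi$.

\begin{theorem}\label{engel}
Let $\varphi$ be the real root of $\varphi^3+3x_1^2\varphi+12x_4=0$. Then $u=x_2+\varphi$ is infinity-harmonic and absolutely minimizing on the Engel group. It is $1$-Lipschitz and homogeneous of degree one. It is not differentiable at any point of $\{x_1=x_4=0\}$, and near each such point $Xu$ takes every value on the unit circle.

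Consequently, on a sub-Riemannian Carnot group of rank two, all infinity-harmonic functions are differentiable if and only if the step is at most two.
\end{theorem}

\subsection{Discussion}

As in \cite{ESa}, we stretch a solution that is close to a linear function in the directions transversal to the gradient. In the limit the norm is replaced by its osculating quadratic form, and the group by a linear control system. Regularity is thereby reduced to a Liouville theorem for the limit equation.

The closest earlier work is \cite{OA}, which proves Theorem \ref{main} for $k=0$, the Euclidean norm and $\kappa=0$. Three ideas from its Liouville theorem are used here: to measure nonaffinity by a Jensen gap penalized by a variance, to follow an extremal gap down to small scales, and to conclude by a rigidity statement for constant slopes.

The argument of \cite{OA} first shows, by a three-point maximum principle, that solutions are uniformly flat at \emph{all} small scales. That step needs the direction of motion to be linear in the gradient, and the group to be commutative. Neither holds in our setting. We prove instead a Liouville theorem that assumes flatness only at \emph{large} scales (Theorem \ref{liou}). The limits to which it applies are not known beforehand to be continuous, and when $k>0$ they solve an equation of Kolmogorov type. Our main device is a time lag $\delta$ in the Jensen gap. With the lag, the gap can be localized in space at a cost of order $\delta$ (Proposition \ref{conv}), and it stays small at the initial time even for discontinuous limits.

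We also use the blow-up argument of Crandall and Evans \cite{CE}, half-relaxed limits \cite{BP}, the convexity of Hopf--Lax flows of subsolutions (see \cite{ACJS}), and a small perturbation scheme in the spirit of \cite{Sa2}. Apart from standard facts on viscosity solutions \cite{CIL}, the proof of Theorem \ref{main} is self-contained. It does not give an explicit exponent.

The paper is organized as follows. Section \ref{s2} deduces Theorem \ref{main} from the Liouville theorem. Section \ref{s3} establishes the convexity estimate for the gap, and Section \ref{s4} proves the Liouville theorem. Section \ref{s5} contains the proof of Theorem \ref{engel} and some open problems. Throughout, $M[\pi]=\langle M\pi,\pi\rangle$ for a symmetric matrix $M$.

\section{Relation to a limit equation}\label{s2}

In this section constants depend only on $\G$ and the norm.

Let $J_\lambda x$ be the covector $\lambda\cdot[x,\cdot]$. By \eqref{M}, $J_\lambda$ is invertible for $\lambda\ne0$. Consider the map taking a velocity $\xi=\dot x\in L^2(0,T)$ to the endpoint of the horizontal curve issued from $0$. A covector applied to its differential is a functional of the form $\eta\mapsto\int(p_0+J_\lambda x(s))\cdot\eta(s)\,ds$. At a nonconstant curve this functional vanishes only if the covector does, so the differential is onto. By the multiplier rule, a minimizing geodesic of unit speed therefore satisfies
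\begin{equation}\label{geo}
\dot x=e(p_0+J_\lambda x),\qquad \|p_0+J_\lambda x\|_*=1,
\end{equation}
for some $p_0,\lambda$. In particular, it is smooth.

\begin{lemma}\label{cone}
Let $u\in\cS(\Omega,\kappa)$ and $g\in U\Subset\Omega$, with $U$ open. Let $\chi\in C^2$ satisfy $\chi(0)=0$, and $\chi'>0$, $(\chi')^2\chi''<-\kappa$ on the range of $d(g,\cdot)$ over $\overline U$. If $u-u(g)\le\chi(d(g,\cdot))$ on $\partial U$, the same holds in $U$.
\end{lemma}

\begin{proof}
Otherwise the difference has a positive maximum at some $g'\in U\setminus\{g\}$. Let $\gamma$ be a minimizing geodesic of unit speed from $g$ to $g'=\gamma(T)$, continued past $T$ by \eqref{geo}, and let $\xi$ be its velocity. Since the endpoint map is a submersion, there are smooth $\eta_1,\dots,\eta_{m+k-1}$ such that the position at time $s$ of the curve with velocity $\xi+\sum\theta_j\eta_j$ is a local diffeomorphism in $(s,\theta)$ near $(T,0)$. The length of this curve defines a smooth function $\varrho\ge d(g,\cdot)$ near $g'$, with $\varrho(\gamma(s))=s$.

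At $g'$ we have $\|X\varrho\|_*\le1$, since $\varrho$ touches a $1$-Lipschitz function, and $X\varrho\cdot\xi=1$. Hence $e(X\varrho)=\xi$ and $X\varrho\cdot\dot\xi=\frac d{ds}\|\xi\|=0$. Differentiating $\varrho(\gamma(s))=s$ twice gives $\Delta_\infty\varrho(g')=0$. So $\Delta_\infty(\chi\circ\varrho)(g')=(\chi')^2\chi''<-\kappa$, a contradiction.
\end{proof}

The lemma applies to $-u$ as well. Taking $\chi(s)=L(s-s^2/4r)$ shows that, if $B_r(g)\Subset\Omega$,
\begin{equation}\label{lip}
|u(g')-u(g)|\le C\bigl(r^{-1}\osc_{B_r(g)}u+(\kappa r)^{1/3}\bigr)d(g,g'),\qquad g'\in B_r(g).
\end{equation}

We next introduce coordinates adapted to a covector $P\ne0$. Let $e=e(P)$, $\hat P=P/\|P\|_*$ and $Y=\ker P$. Give $Y$ the inner product defined by the Hessian of the norm at $e$, so that $\|e+y\|=1+\frac12|y|^2+O(|y|^3)$. For $p\in Y$, let $p^\flat$ be the covector that vanishes on $e$ and equals $\langle p,\cdot\rangle$ on $Y$. By duality, for bounded $p,q$,
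\begin{equation}\label{dual}
P'=(1+\e^2q)\hat P+\e p^\flat\ \Longrightarrow\ e(P')=e+\e p+O(\e^2),\quad \|P'\|_*=1+\e^2\bigl(q+\tfrac12|p|^2\bigr)+O(\e^3).
\end{equation}
The map $Ay=[e,y]$ sends $Y$ onto $\R^k$. Write $W=Y\times\R^k$, $w=(y,z)$ and $\zeta=(w,t)$, and set
\[
\Theta(y,z,t)=\Theta_{P,\e}(y,z,t)=(\e y,\e z)\cdot(te,0).
\]
In these coordinates the product is
\begin{equation}\label{law}
(y,z,t)(y',z',t')=\bigl(y+y',\ z+z'+tAy'+\tfrac\e2[y,y'],\ t+t'\bigr),
\end{equation}
and the element $se+\e y$ of $\R^m$ has coordinates $(y,\frac s2Ay,s)$. A horizontal curve with velocity $e+\e a(t)$ solves $\dot w=B(t)a+(0,\frac\e2[y,a])$, where $B(t)a=(a,tAa)$. Put
\[
N(t)=B(t)B(t)^\top,\qquad \Gamma(t,t')=\int_t^{t'}N(s)\,ds,\qquad c(\zeta,\zeta')=\tfrac12\Gamma(t,t')^{-1}[w'-w]\quad(t<t').
\]
The matrix $\Gamma(t,t')$ is positive definite for $t<t'$, because $A$ is onto, and its smallest eigenvalue tends to infinity as $t\to-\infty$ or $t'\to\infty$. The number $c(\zeta,\zeta')$ is the least value of $\frac12\int|a|^2$ over controls that steer $\dot w=Ba$ from $\zeta$ to $\zeta'$. The optimal control is $a(s)=B(s)^\top\pi$, with momentum $\pi=\Gamma(t,t')^{-1}(w'-w)$. It is affine in $s$.

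\begin{lemma}\label{dist}
\textup{(i)} If $h=\Theta_{P,1}(y,z,t)\ne0$ and $d=d(h)$, then $|y|^2+d^{-2}|z|^2\le Cd\,(d-|t|)$.

\textup{(ii)} For $t<t'$ and small $\e$, there is a horizontal curve from $\Theta\zeta$ to $\Theta\zeta'$ of length $t'-t+\e^2(c(\zeta,\zeta')+o(1))$, whose coordinates converge to the optimal path as $\e\to0$. This is locally uniform in $P,\zeta,\zeta'$.
\end{lemma}

\begin{proof}
(i) Suppose $t\ge0$; the other case is symmetric. Along a minimizing geodesic of unit speed, strong convexity gives $|\dot y|^2\le C(1-\dot t)$. Thus $\int|\dot y|\le C\sqrt{d(d-t)}$. Since $|\dot z|\le Cd\,|\dot y|$, the claim follows.

(ii) Use the velocity $e+\e B(s)^\top\pi$. As $\e\to0$ the endpoint converges to $w+\Gamma(t,t')\pi$ in $C^1_{\rm loc}$, as a function of $\pi$. Hence $w'$ is reached with some $\pi_\e$ that converges to the optimal momentum. Now expand the length.
\end{proof}

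\begin{lemma}\label{blow}
If $u$ is infinity-harmonic near $0$, then $r_j^{-1}(u\circ\dil_{r_j}-u(0))\to P\cdot x$ locally uniformly, for some $r_j\to0$ and some $P$.
\end{lemma}

\begin{proof}
Let $L^\pm(g,r)=r^{-1}\max_{\overline B_r(g)}\pm(u-u(g))$. By Lemma \ref{cone}, these are nondecreasing in $r$. If $g_r$ attains $L^+(0,r)$, then $L^+(0,r)\le L^-(g_r,r)\le L^-(g_r,R)$ for $r<R$. This and the symmetric inequality show that $L^\pm(0,r)$ have a common limit $L$ as $r\to0$. By \eqref{lip}, some sequence of rescalings converges to an entire infinity-harmonic $U$, for which $L^\pm(0,R)=L$ for all $R$. Letting $R\to\infty$ in $L^\pm(g,r)\le L^\pm(g,R)$ shows that $U$ is $L$-Lipschitz.

Assume $L>0$. Points at which $U$ attains its extrema on $\overline B_R$ are at distance $2R$ from each other. Letting $R\to\infty$ gives an isometric line $\gamma$ through $0$, with $U(\gamma(s))=Ls$. It satisfies \eqref{geo} on each bounded interval. The value of $\lambda$ does not depend on the interval, since $\lambda\mapsto J_\lambda\dot x(0)$ is injective. If $\lambda\ne0$, then $x(s)$ is bounded and $z(s)=O(s)$, so $d(\gamma(s))=O(|s|^{1/2})$, which is impossible. Hence $\gamma(s)=se$, where $e=e(\hat P)$ for some $\hat P$ with $\|\hat P\|_*=1$.

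By \eqref{law}, a dilation and Lemma \ref{dist}(ii), we have $d(h,\pm se)\le s\mp\hat P\cdot x(h)+o(1)$ as $s\to\infty$. The Lipschitz bound now gives $U=L\hat P\cdot x$.
\end{proof}

\begin{definition}
Let $Z(r,\e,P)=\{\Theta_{P,\e}(y,z,t):|y|\le r,\ |z|\le r^2,\ |t|\le r\}$, where $0<\e\le1$. A function $u$ on $\Omega$ is \emph{$\e$-flat at $(g,r)$ with slope $P$} if $\frac12\le\|P\|_*\le2$, $gZ(r,\e,P)\subset\Omega$, and
\[
|u(gh)-u(g)-P\cdot x(h)|\le\e^2r,\qquad h\in Z(r,\e,P).
\]
\end{definition}

Note that $B_{\e r/C}\subset Z(r,\e,P)\subset B_{Cr}$.

\begin{lemma}\label{slopes}
Let $u$ be $\e$-flat at $(g,r)$ with slope $P$.

\textup{(i)} If $u$ is $\e'$-flat at $(g',r')$ with slope $P'$, where $\e'/\e,\,r'/r\in[\frac12,2]$ and $g'\in gZ(r/2,\e,P)$, then $\|P-P'\|_*\le C\e$ and $|\|P\|_*-\|P'\|_*|\le C\e^2$.

\textup{(ii)} If $u\in\cS(\Omega,\e^2/r)$, then $\limsup_{h\to0}|u(gh)-u(g)|/d(h)\le\|P\|_*+C\e^2$.
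\end{lemma}

\begin{proof}
(i) By \eqref{law}, the point $g'\cdot(se+y)$ lies in the first cylinder if $y\in Y$, $|s|\le r/C$ and $|y|\le\e r/C$. The same is true for the second cylinder, with its own $e$ and $Y$. If $g'\xi$ lies in both, then $|(P-P')\cdot\xi|\le C\e^2r$. Vectors $\xi$ whose length is a small multiple of $\e r$ give the first bound, and so $|e(P)-e(P')|\le C\e$. We may then take for $\xi$ a small multiple of $re$, and get $|(P-P')\cdot e|\le C\e^2$. Finally, $P'\cdot e=\|P'\|_*+O(\e^2)$.

(ii) Apply Lemma \ref{cone} to $\pm u$ in the cylinder, with $\chi(s)=(\|P\|_*+M\e^2)s-8\e^2s^2/r$ and $M$ a large constant. In the relevant range $\chi'\ge\frac12$ and $\chi(s)\ge(\|P\|_*+\frac12M\e^2)s$. We need $\chi(d)\ge\|P\|_*|t|+\e^2r$ on the boundary. This is clear if $d\ge2r/M$. Otherwise the point is on the lateral boundary, and Lemma \ref{dist}(i) gives $d-|t|\ge M\e^2r/C\ge2\e^2r$.
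\end{proof}

We now describe the limit problem. Give $W\times\R$ the product \eqref{law} with $\e=0$. For $\psi\in C^2$, put $\pi=D_w\psi(\zeta)$ and $a=B(t)^\top\pi$, and define
\begin{equation}\label{A}
\cA\psi(\zeta)=\frac{d^2}{ds^2}\psi\bigl(\zeta\cdot(sa,\tfrac12s^2Aa,s)\bigr)\Big|_{s=0}=D^2\psi[(N(t)\pi,1)]+\tfrac12N'(t)[\pi].
\end{equation}
A \emph{solution pair} $v=(\ov,\uv)$ consists of locally bounded functions $\uv\le\ov$ on $W\times\R$, such that $\ov$ is an upper semicontinuous viscosity solution of $\cA\ov\ge0$, and $\uv$ is a lower semicontinuous viscosity solution of $\cA\uv\le0$. A formula for $v$ is understood to apply to both components.

For $p\in Y$ and $r>0$, the map $\beta_{p,r}(y,z,t)=(r(y+tp),r^2(z+\frac12t^2Ap),rt)$ is an automorphism. It takes paths with control $a$ to paths with control $a+p$. Hence, by the first formula in \eqref{A}, the transformation
\begin{equation}\label{tr}
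\tilde v(\zeta')=r^{-1}\bigl[v(\zeta\cdot\beta_{p,r}\zeta')-b\bigr]-\langle p,y'\rangle-\bigl(E+\tfrac12|p|^2\bigr)t'
\end{equation}
preserves solution pairs. A composition of such transformations is again one, and the parameters $p$ and $E$ add.

\begin{definition}
Fix $K<\infty$, and let $Q=\{|y|,|z|,|t|\le1\}$. A triple $(b,p,E)$ is a \emph{fit at $(\zeta,r)$} if $|\tilde v|\le K$ on $Q$. For $\rho\in[0,1]$, let $\cX_\rho$ be the set of solution pairs that have a fit at every $(\zeta,r)$ with $r>0$ and $r\ge\rho$. A pair is \emph{normalized} if $(0,0,0)$ is a fit at $(0,1)$.
\end{definition}

The following result is proved in Section \ref{s4}.

\begin{theorem}\label{liou}
Let $v\in\cX_1$. Suppose that, for some $C$ and whenever $0<t'-t\le1$,
\begin{equation}\label{cross}
\ov(\zeta')-\uv(\zeta)\le c(\zeta,\zeta')+C(t'-t)\log\bigl(2+|\zeta|+|\zeta'|+c(\zeta,\zeta')\bigr).
\end{equation}
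Then $\ov=\uv=b+\langle p,y\rangle+qt$ for some constants $b,p,q$.
\end{theorem}

\begin{proposition}\label{improve}
There is an integer $n\ge2$ with the following property. Let $\e\le1/n$ and $u\in\cS(\Omega,\e^2/(nr))$. Suppose that $u$ is $2^{i/n}\e$-flat at $(g,2^ir)$ for all $g\in B_{2^nr}(g_0)$ and $0\le i\le n$, and that the slope at $(g_0,r)$ has norm in $[\frac34,\frac32]$. Then $u$ is $2^{-1/n}\e$-flat at $(g_0,r/2)$.
\end{proposition}

\begin{proof}
Suppose that for each $n$ there is a counterexample $u_n$, with $\e=\e_n$. We may take $g_0=0$ and $r=1$, and assume that the slopes $P_n$ at $(0,1)$ converge to some $P$. Identify $\ker P_n$ with $\ker P$ by isometries that tend to the identity. With $\Theta=\Theta_{P_n,\e}$, define $v_n$ by
\[
u_n\circ\Theta=u_n(0)+\|P_n\|_*\,(t+\e^2v_n).
\]
Write the slope at $(\Theta\zeta,2^i)$ as $P'=\|P_n\|_*((1+\e^2q)\hat P_n+\e p^\flat)$, and define $E$ by $\|P'\|_*=\|P_n\|_*(1+\e^2E)$. Suppose that $\zeta,i,p,E$ stay bounded as $n\to\infty$. Then $q=E-\frac12|p|^2+o(1)$. By \eqref{dual} and \eqref{law}, the cylinder at $(\Theta\zeta,2^i)$, read in the coordinates $\Theta$, is the image of $Q$ under a map that differs by $o(1)$ in $C^1$ from $\zeta\cdot\beta_{p,2^i}$. On this cylinder, flatness says that
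\begin{equation}\label{fitn}
|v_n(\zeta\zeta')-v_n(\zeta)-\langle p,y'\rangle-qt'|\le C2^i .
\end{equation}

Lemma \ref{slopes}(i) gives $|p|+|E|\le Ci$ at the center $0$. It follows that a given $\zeta$ lies in the half-size cylinder at $(0,2^i)$ once $2^i\ge C(2+|\zeta|)^2$ and $n$ is large. Use the lemma to move the center to $\zeta$, and then to change the radius. For $n$ large, locally uniformly in $(\zeta,i)$, we get
\begin{equation}\label{logn}
|p|+|E|\le C\log(2+|\zeta|+2^i).
\end{equation}
In particular the $v_n$ are locally uniformly bounded. Pass to a subsequence along which $v_n(\zeta)$, $p$ and $E$ converge for all $i$ and all $\zeta$ in a countable dense set. Let $\ov,\uv$ be the upper and lower half-relaxed limits of $v_n$. By \eqref{fitn}, they have a fit at every $(\zeta,r)$ with $r\ge1$: use a nearby center from the dense set and a dyadic radius in $[2r,4r]$.

Let $\psi\in C^2$ and $\Psi\circ\Theta=t+\e^2\psi$. With $a$ as in \eqref{A}, we have $X\Psi=(1+\e^2\psi_t)\hat P_n+\e(a+o(1))^\flat$. By \eqref{dual}, the vector $\xi$ in the definition of $\Delta_\infty\Psi$ is $(1+o(1))e+\e(a+o(1))$. The coordinate $t$ is affine along $s\mapsto g\cdot s\xi$. Therefore $\Delta_\infty\Psi=\e^2(\cA\psi+o(1))$, locally uniformly. Since $u_n\in\cS(\Omega,\e^2/n)$, it follows that $(\ov,\uv)$ is a solution pair.

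By Lemma \ref{slopes}(ii) and \eqref{logn}, the pointwise Lipschitz constant of $u_n$ at $\Theta\zeta$ is at most $\|P_n\|_*(1+C\e^2\log(2+|\zeta|))$. Integrating along the curves of Lemma \ref{dist}(ii) gives \eqref{cross}.

By Theorem \ref{liou}, and since $v_n(0)=0$, we conclude that $v_n\to\langle p,y\rangle+qt$ locally uniformly. Let $P_n'=\|P_n\|_*((1+\e^2q)\hat P_n+\e p^\flat)$. The cylinder $Z(\frac12,2^{-1/n}\e,P_n')$ is bounded in the coordinates $\Theta$, so on it $u_n-u_n(0)-P_n'\cdot x=o(\e^2)$. This contradicts the choice of $u_n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
\emph{Step 1.} We show that there are $\eta_0\in(0,1)$ and $\alpha_0>0$ with the following property. If $u\in\cS(B_1,\eta_0)$, $u(0)=0$ and $|u-\hat P\cdot x|\le\eta_0$ in $B_1$, where $\|\hat P\|_*=1$, then
\begin{equation}\label{taylor}
|u-P\cdot x|\le Cd^{1+\alpha_0}\ \text{ in }B_1,\qquad\text{for some $P$ with }\|P\|_*\le C.
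\end{equation}

Take $n$ from Proposition \ref{improve}. Let $r_j=2^{-j}r_*$ and $\e_j=2^{-j/n}\e_*$, where $r_*$ and $\e_*$ are small constants. We claim that $u$ is $\e_j$-flat at $(g,r_j)$, with some slope $P_j(g)$, for all $j\ge0$ and $g\in B_{2^{n+1}r_j}$. If $\eta_0$ is small, this holds for $j\le n$ with slope $\hat P$, and also $\eta_0\le\e_j^2/(nr_j)$ for all $j$. Suppose the claim holds up to some $j\ge n$. By Lemma \ref{slopes}(i), $|\|P_j(g)\|_*-1|\le C\sum_i\e_i^2\le\frac14$. The proposition then gives the claim for $j+1$.

By the same lemma, $P_j(0)$ converges to some $P$, with $\|P_j(0)-P\|_*\le C\e_j$. So $|u-P\cdot x|\le C\e_j^2r_j$ on $B_{\e_jr_j/C}$. This is \eqref{taylor} with $\alpha_0=1/(n+1)$.

\emph{Step 2.} There are $\kappa_0\in(0,\eta_0/8)$ and $\rho_0>0$ with the following property. If $u\in\cS(B_1,\kappa_0)$, $u(0)=0$ and $|u|\le1$, then
\[
|u-P\cdot x|\le\tfrac14\eta_0\rho\ \text{ in }B_\rho,\qquad\text{for some $P$ and some }\rho\in[\rho_0,\tfrac18].
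\]
Indeed, by \eqref{lip}, a sequence of counterexamples with $\kappa_0,\rho_0\to0$ would have an infinity-harmonic limit, contradicting Lemma \ref{blow}.

If $\|P\|_*\ge\frac14$, Step 1 applies to $u\circ\dil_\rho/(\rho\|P\|_*)$, and so $u$ satisfies \eqref{taylor} with a larger $C$. Otherwise $2u\circ\dil_\rho/\rho$ satisfies the hypotheses of the present step, and we repeat. After $j$ repetitions we have $|u|\le2^{-j}R_j$ in $B_{R_j}$, where $R_0=1$ and $\rho_0\le R_{i+1}/R_i\le\frac18$. Choose $\alpha\in(0,\alpha_0]$ with $\rho_0^\alpha\ge\frac12$, so that $2^{-j}\le R_j^\alpha$.

If the process never stops, then $|u|\le Cd^{1+\alpha}$. If it stops at stage $j$, there is $P$ with $\|P\|_*\le C2^{-j}$ and $|u-P\cdot x|\le C2^{-j}R_j^{-\alpha}d^{1+\alpha}$ in $B_{R_j}$. For $R_{i+1}\le d\le R_i$ and $i<j$, we have $|u-P\cdot x|\le C2^{-i}R_i\le Cd^{1+\alpha}$. In all cases \eqref{taylor} holds with exponent $\alpha$.

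\emph{Step 3.} For $u$ as in the theorem and $g\in B_{1/2}$, apply Step 2 to a suitable multiple of $u(g\cdot\dil_{1/2}(\cdot))-u(g)$. This gives $Xu(g)$, with $\|Xu(g)\|_*\le CM$ and
\[
|u(gh)-u(g)-Xu(g)\cdot x(h)|\le CM\,d(h)^{1+\alpha},\qquad d(h)<\tfrac12 .
\]
For nearby $g$ and $g'$, compare the two expansions at $g'$ and at the points $g'\xi$ with $\|\xi\|=d(g,g')$. This yields the H\"older bound.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
(i) The proof of Lemma \ref{cone} applies to \eqref{game} whenever $\chi'>0$ and $2\chi''<-\sup|f|$. So $u$ is Lipschitz on a neighborhood $U$ of any given point, with some constant $L$. Test functions touching $u$ there have $\|X\psi\|_*\le L$, and hence $u\in\cS(U,L^2\sup|f|)$.

(ii) Apply the theorem to $u\circ\dil_R$ and let $R\to\infty$. This shows that $Xu$ is constant.
\end{proof}

\section{Convexity of the gap}\label{s3}

From now on constants depend only on $A$ and $K$, unless indicated otherwise. We write $p(\zeta,r)$ and $E(\zeta,r)$ for the components of a fit at $(\zeta,r)$. To \emph{normalize at $(\zeta,r)$} is to apply \eqref{tr} with such a fit; this takes $\cX_\rho$ into $\cX_{\rho/r}$. Put
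\[
\ell(w)=\log(2+|w|),\qquad \omega(w)=(1+|w|^2)^{1/4}.
\]
There is one further symmetry, the \emph{reversal} $(\ov,\uv)\mapsto(-\uv\circ\vartheta,-\ov\circ\vartheta)$, where $\vartheta(y,z,t)=(y,-z,-t)$. It preserves $\cX_\rho$ and \eqref{cross}.

\begin{lemma}\label{growth}
Let $v\in\cX_\rho$ be normalized. Then, for $r\ge\rho$ and $|t|\le T$ respectively,
\begin{align}
|p(\zeta,r)|+|E(\zeta,r)|&\le C\log(2+|\zeta|+r+r^{-1}),\label{g1}\\
|v(y,z,t)|&\le C_T(1+|y|+|z|^{1/2})^{3/2}.\label{g2}
\end{align}
Members of $\cX_0$ are continuous, with $\ov=\uv$. If $v_n\in\cX_{\rho_n}$ are normalized and $\rho_n\to0$, then a subsequence converges locally uniformly to a member of $\cX_0$.
\end{lemma}

\begin{proof}
Consider a fit $(b,p,E)$ at $(\zeta,r)$, where $\zeta\in\beta_{0,1/2}Q$ and $r\in[\frac12,2]$. Evaluating it at $\zeta\cdot(y,0,0)$, for $|y|$ a small constant, gives $|p|\le C$. Evaluating it at $\zeta\cdot\beta_{p,1}(0,0,t)$, for a small constant $t$, gives $|E|\le C$.

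By invariance, $p$ and $E$ change by at most $C$ when the radius is doubled or halved, or when the center is moved within the half-size box. So $|p(0,R)|+|E(0,R)|\le C\log R$ for $R\ge2$. The point $\zeta$ lies in the half-size box at $(0,R)$ for $R=C(2+|\zeta|)^2$, and \eqref{g1} follows. If $|t|\le T$, it lies in that box already for $R=C_T(1+|y|+|z|^{1/2})$, and \eqref{g2} follows.

By \eqref{g1}, for $\rho\le r\le\frac12$ the oscillation of $v$ is $O(r\log^2r)$ on a neighborhood of $\zeta$ that depends only on $r$ and $\zeta$. The remaining claims follow from the Arzel\`a--Ascoli argument and the stability of viscosity solutions.
\end{proof}

\begin{lemma}\label{sums}
Let $v$ be a solution pair and $\lambda_i\ne0$. Let $v_i=\ov$ if $\lambda_i>0$, and $v_i=\uv$ if $\lambda_i<0$. Let $t_i(\cdot)$ be affine and $\Phi$ be $C^2$. Suppose that
\[
\textstyle\sum_i\lambda_iv_i(w_i,t_i(\tau))-\Phi((w_i)_i,\tau)
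\]
has a local maximum at $((w_i)_i,\tau)$. Put $\pi_i=\lambda_i^{-1}D_{w_i}\Phi$ and $\Gamma_i(s)=\Gamma(t_i(\tau),t_i(\tau+s))$. Then
\[
I(s)=\Phi\bigl((w_i+\Gamma_i(s)\pi_i)_i,\tau+s\bigr)-\tfrac12\textstyle\sum_i\lambda_i\Gamma_i(s)[\pi_i]\qquad\text{satisfies}\quad I''(0)\ge0 .
\]
\end{lemma}

\begin{proof}
We may assume that the maximum is strict. Replace $t_i(\tau)$ by independent variables $s_i$, and subtract $j\sum(s_i-t_i(\tau))^2$. As $j\to\infty$, there are local maxima that converge to the given one. At these points apply the theorem of sums \cite[Theorem 3.2]{CIL}, regarding $\tau$ as the variable of the zero function. It gives matrices $X_i$ from the closed superjets of $\lambda_iv_i$, and by \eqref{A},
\[
X_i[(N\pi_i,1)]+\tfrac12\lambda_iN'[\pi_i]\ge0 .
\]
Evaluate the matrix inequality of that theorem on the vector $\nu$ whose components are $t_i'\,(N\pi_i,1)$, and $1$ in the variable $\tau$. This vector is in the kernel of the Hessian of the penalty. In the limit we get $D^2\Phi[\nu]+\frac12\sum\lambda_i(t_i')^2N'[\pi_i]\ge0$, with $N'$ evaluated at $t_i(\tau)$. The left side equals $I''(0)$.
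\end{proof}

For $v\in\cX_1$, $\zeta=(w,t)$, $\tau>0$ and $\delta\ge0$, define
\begin{align*}
F(\zeta,\tau)&=\max_{\zeta'\in W\times\{t+\tau\}}\bigl[\ov(\zeta')-c(\zeta,\zeta')\bigr],\\
G(\zeta;\tau,\delta)&=\inf_{\zeta_0\in W\times\{t-\tau\}}\bigl[F(\zeta_0,\tau+\delta)+c(\zeta_0,\zeta)\bigr]-\uv(\zeta).
\end{align*}
We call $G$ the \emph{gap}, $\delta$ the \emph{lag} and $\zeta_0$ the \emph{vertex}. By \eqref{g2}, the maximum is attained, and $F$ and $G$ are upper semicontinuous. Under \eqref{tr},
\begin{equation}\label{Gtr}
\tilde G(\zeta';\tau,\delta)=r^{-1}G(\zeta\cdot\beta_{p,r}\zeta';r\tau,r\delta)-E\delta .
\end{equation}

The gap has a dual description. Let $t_0=t-\tau$ and $t_1=t+\delta$, with $\delta>0$. For weights $\lambda_i>0$ of sum one and points $w_i$ with mean $\bar w$, we have
\begin{equation}\label{jensen}
G(\zeta;\tau,\delta)\ge\sum_i\lambda_i\ov(w_i,t_1)-\uv(\zeta)-\tfrac12\sum_i\lambda_i\Gamma(t_0,t_1)^{-1}[w_i-\bar w]-c(\zeta,(\bar w,t_1)).
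\end{equation}
To see this, bound the maximum in $F$ from below by the average over the $w_i$, and use $c(\zeta_0,(\bar w,t_1))\le c(\zeta_0,\zeta)+c(\zeta,(\bar w,t_1))$.

Equality holds in \eqref{jensen} for a suitable choice. Indeed, $F(\zeta_0,\tau+\delta)+c(\zeta_0,\zeta)$ is a maximum of strictly convex quadratic functions of the vertex. At its minimum point, a convex combination of the gradients of finitely many active ones vanishes. So there are maximizers $w_i$ for $F(\zeta_0,\tau+\delta)$ and weights $\lambda_i$ such that $\zeta$ lies on the optimal path from $\zeta_0$ to $(\bar w,t_1)$. These give equality.

\begin{lemma}\label{FG}
Let $v\in\cX_\rho$.

\textup{(i)} $F(\zeta,\cdot)$ is convex on $(0,\infty)$.

\textup{(ii)} If $a$ is the optimal control from $\zeta$ to a maximizer for $F(\zeta,\tau)$, and $r=\max(\tau,1)$, then $\int|a-p(\zeta,r)|^2\le Cr$.

\textup{(iii)} For $\tau,\delta\le T$, we have $G(\zeta;\tau,\delta)\le C_T+\delta E(\zeta,1)$. For $\tau\ge\rho$ and $\delta\le\tau$,
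\begin{equation}\label{lag}
0\le G(\zeta;\tau,0)\le C\tau,\qquad |G(\zeta;\tau,\delta)-G(\zeta;\tau,0)-\delta E(\zeta,\tau)|\le C\delta .
\end{equation}
\end{lemma}

\begin{proof}
(i) Suppose $F(\zeta,\cdot)-\psi$ has a local maximum at $\tau$. Apply Lemma \ref{sums} with one point and $\Phi=c(\zeta,(w',t+\tau))+\psi(\tau)$. Then $I(s)-\psi(\tau+s)$ is constant, so $\psi''(\tau)\ge0$. This property characterizes convexity.

(ii) Normalize at $(\zeta,r)$, so that $\zeta=0$ and $\tau\le1$. Comparison with the zero control and \eqref{g2} give $c\le C(1+|w'|)^{3/2}$ at the maximizer. Also $|w'|\le Cc^{1/2}$. So $c\le C$.

(iii) For the first bound, normalize at $(\zeta,1)$, use the vertex $(0,-\tau)$, and apply \eqref{g2} and \eqref{Gtr}. For \eqref{lag}, normalize at $(\zeta,\tau)$, so that $\zeta=0$ and $\tau=1$. The lower bound is immediate from $\ov\ge\uv$. By \eqref{g2}, for all $\delta\in[0,1]$ the infimum may be restricted to a fixed bounded set of vertices. For these, $F(\zeta_0,\cdot)$ is convex and bounded by $C$ on $[\frac12,3]$. It is therefore Lipschitz on $[1,2]$, with a constant $C$.
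\end{proof}

The next result is the main estimate.

\begin{proposition}\label{conv}
Let $v\in\cX_1$ be normalized, $T\ge2$, $|t_0|\le T$ and $0<\eta\le1$. Let either $\delta(\tau)=\eta$ or $\delta(\tau)=\eta\tau$, and set
\[
\Xi(\tau)=\sup_{w\in W}\bigl\{G((w,t_0+\tau);\tau,\delta(\tau))-\delta(\tau)\omega(w)\bigr\}.
\]
In the first case $\Xi-C_T\eta\tau^{1/2}$ is convex on $(0,T]$. In the second case $\Xi+C_T\eta\tau^{3/2}$ is convex on $(0,T]$.
\end{proposition}

\begin{proof}
In this proof constants may depend on $T$. By Lemma \ref{FG}(iii) and \eqref{g1}, the supremum is attained, and $\Xi$ is upper semicontinuous. It suffices to show that
\begin{equation}\label{goal}
\psi''(\tau)\ge-C\delta(\tau)\tau^{-3/2}
\end{equation}
whenever $\psi\in C^2$ and $\Xi-\psi$ has a local maximum at $\tau\in(0,T+1)$.

Let $w_0$ attain the supremum, and put $t=t_0+\tau$ and $t_1=t+\delta(\tau)$. Choose $\lambda_i,w_i$ ($i\ge1$) that give equality in \eqref{jensen} at $(w_0,t)$, and let $\lambda_0=-1$. With the weights held fixed, Lemma \ref{sums} applies to
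\[
\Phi=\tfrac12\sum_{i\ge1}\lambda_i\Gamma(t_0,t_1)^{-1}[w_i-\bar w]+\tfrac12\Gamma(t,t_1)^{-1}[\bar w-w_0]+\delta(\tau)\omega(w_0)+\psi(\tau).
\]
Let $\pi=\Gamma(t,t_1)^{-1}(\bar w-w_0)$ and $\mu=\delta(\tau)D\omega(w_0)$. Then
\[
\pi_0=\pi-\mu,\qquad \pi_i=\pi+\Gamma(t_0,t_1)^{-1}(w_i-\bar w)\quad(i\ge1).
\]
Write $t_1(s)=t+s+\delta(\tau+s)$ and $\Gamma_s=\Gamma(t,t+s)$. Along the curves of Lemma \ref{sums},
\[
w_i(s)-\bar w(s)=\Gamma(t_0,t_1(s))(\pi_i-\pi),\qquad \bar w(s)-w_0(s)=\Gamma(t+s,t_1(s))\pi+\Gamma_s\mu .
\]
Substitute these into $I$, and use $\sum_{i\ge1}\lambda_i\pi_i=\pi$. The terms in $\pi_i-\pi$ add up to a constant, and so do the other terms from the quadratic forms that contain $\pi$. What remains is
\[
I(s)=\text{const}+\tfrac12\Gamma_s[\mu]+\tfrac12\Gamma(t+s,t_1(s))^{-1}[\Gamma_s\mu]+\delta(\tau+s)\,\omega(w_0+\Gamma_s\pi_0)+\psi(\tau+s).
\]
Let $a_0(\cdot)=B(\cdot)^\top\pi_0$. Evaluating $B,N,a_0$ at $t$, the inequality $I''(0)\ge0$ reads
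\begin{equation}\label{second}
-\psi''\le\tfrac12N'[\mu]+\Gamma(t,t_1)^{-1}[N\mu]+\delta D^2\omega[Ba_0]+2\delta'D\omega\cdot Ba_0+\delta D\omega\cdot(B'a_0+B\dot a_0).
\end{equation}

By a left translation and a dilation, $\Gamma(t,t+\delta)^{-1}[B(t)a]\le C|a|^2/\delta$ for all $a\in Y$. So the first two terms are at most $C\delta$.

For the others, note that $\pi_i$ ($i\ge1$) is the momentum of the optimal path from the vertex $\zeta_0=(w_*,t_0)$ to the maximizer $(w_i,t_1)$. Its control is affine, and its duration is at least $\tau$. By Lemma \ref{FG}(ii) and \eqref{g1}, this control is bounded by $C(\ell(w_*)+\tau^{-1/2})$, and its derivative by $C\tau^{-3/2}$. The same bounds hold for the mean control $B^\top\pi$, and hence for $a_0$. The mean control steers $w_*$ to $w_0$, so $|w_0-w_*|\le C\ell(w_*)$ and $\ell(w_*)\le C\ell(w_0)$. Finally, $\ell|D\omega|+\ell^2|D^2\omega|$ is bounded, and $\delta'\le\delta/\tau$. Thus \eqref{second} implies \eqref{goal}.
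\end{proof}

\section{Analysis of entire solutions}\label{s4}We first treat $\cX_0$. For $v\in\cX_0$, put $S(\zeta,r)=(F(\zeta,r)-v(\zeta))/r$. By continuity, $F(\zeta,0+)=v(\zeta)$. So $S$ is nondecreasing in $r$, by Lemma \ref{FG}(i). Under \eqref{tr} it is reduced by $E$, and normalizing shows that $|S(\zeta,r)-E(\zeta,r)|\le C$. Consequently,
\begin{equation}\label{mono}
E(\zeta,r)\le E(\zeta,r')+C,\qquad r\le r'.
\end{equation}
By \eqref{g2}, both $S$ and $G(\cdot\,;\tau,0)$ pass to the limit, locally uniformly, along the sequences of Lemma \ref{growth}.

\begin{lemma}\label{rigid}
If $v\in\cX_0$ and $S(0,r)$ does not depend on $r$, then $v(\cdot,t)$ is affine for every $t$. In particular $G(\cdot\,;\cdot,0)=0$.
\end{lemma}

\begin{proof}
Subtracting an affine function of $t$, we may assume that $v(0)=0$ and $F(0,r)=0$ for all $r$. Fix $\zeta$, and let $\zeta_T$ be a maximizer for $F(\zeta,T-t)$. By Lemma \ref{FG}(ii) and \eqref{g1}, the optimal control from $\zeta$ to $\zeta_T$ is $O(\log T)$. One can join this path from $0$ at time $|t|+1$, at a cost $O(\log^2T)$. Hence $F(\zeta,T-t)\le F(0,T)+O(\log^2T)$. By monotonicity, $S(\zeta,r)\le0$ for all $r$. That is,
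\begin{equation}\label{sub}
v(\zeta')-v(\zeta)\le c(\zeta,\zeta')\qquad\text{whenever }t<t'.
\end{equation}

For each $T$ there is $\zeta_+$ at time $T$ with $v(\zeta_+)=c(0,\zeta_+)$. There is also $\zeta_-$ at time $-T$ with $v(\zeta_-)=-c(\zeta_-,0)$. To see this, let $S^-(\zeta,r)$ be the maximum of $(v(\zeta)-v(\zeta_0)-c(\zeta_0,\zeta))/r$ over $\zeta_0$ at time $t-r$. It is continuous in $\zeta$ and, by reversal, nondecreasing in $r$. A maximizer $\zeta_r$ for $F(0,r)$, with $r<T$, satisfies $S^-(\zeta_r,T)\ge S^-(\zeta_r,r)\ge0$. Since $\zeta_r\to0$ as $r\to0$, we get $S^-(0,T)\ge0$, and \eqref{sub} gives equality.

Let $\pi_\pm$ be the momenta of the two paths. Apply \eqref{sub} to $(\zeta,\zeta_+)$ and to $(\zeta_-,\zeta)$. For $|t|<T$ this gives
\begin{align*}
v(w,t)&\ge\pi_+\cdot w-\tfrac12\Gamma(0,t)[\pi_+]-\tfrac12\Gamma(t,T)^{-1}[w-\Gamma(0,t)\pi_+],\\
v(w,t)&\le\pi_-\cdot w-\tfrac12\Gamma(0,t)[\pi_-]+\tfrac12\Gamma(-T,t)^{-1}[w-\Gamma(0,t)\pi_-].
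\end{align*}
Taking $t=0$ shows that $\pi_+=\pi_-=D_wv(0)$, which does not depend on $T$. Letting $T\to\infty$ proves the first claim. For the second, choose the vertex from which $\zeta$ is reached with momentum $D_wv$.
\end{proof}

\begin{lemma}\label{ascent}
Given $\Lambda,\theta>0$, there is $\tau_0\in(0,1)$ with the following property. If $v\in\cX_0$, $\tau\le\tau_0$ and $E(\zeta,\tau)\ge E(\zeta,1)-\Lambda$, then $G(\zeta;\tau,0)\le\theta\tau$.
\end{lemma}

\begin{proof}
Suppose there are counterexamples $v_n,\zeta_n,\tau_n$ with $\tau_n\to0$. The function $S(\zeta_n,\cdot)$ increases by at most $\Lambda+C$ on $[\tau_n,1]$. By the pigeonhole principle, there are $r_n$ and $L_n\to\infty$ such that $[r_n/L_n,L_nr_n]\subset[\tau_n,1]$, and the increase over this subinterval tends to zero.

Normalize at $(\zeta_n,r_n)$, keeping the name $v_n$, and let $\sigma_n=\tau_n/r_n\to0$. By \eqref{Gtr} and \eqref{mono}, we now have
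\[
G(0;\sigma_n,0)>\theta\sigma_n,\qquad E(0,\sigma_n)\ge-\Lambda-C.
\]
A subsequence of $v_n$ converges to a function as in Lemma \ref{rigid}. Along it, $G(\cdot\,;1,0)\to0$ locally uniformly.

Fix $\eta\in(0,1]$. Let $\Xi_n$ be as in Proposition \ref{conv}, with $t_0=-\sigma_n$, $T=2$ and $\delta(\tau)=\eta\tau$. By \eqref{lag}, \eqref{mono} and \eqref{g1}, for $\tau\le1$,
\[
\Xi_n(\tau)\le\sup_w\bigl\{G((w,t_0+\tau);\tau,0)+\eta\tau(C\ell(w)-\omega(w))\bigr\}.
\]
Since $G(\cdot\,;\tau,0)\le C\tau$, this gives $\Xi_n(\tau)\le C\tau$ and $\limsup_n\Xi_n(1)\le C\eta$. The convexity of $\Xi_n+C\eta\tau^{3/2}$ then yields $\Xi_n(\sigma_n)\le\sigma_n(C\eta+o(1))$. On the other hand, taking $w=0$ and using \eqref{lag} gives $\Xi_n(\sigma_n)\ge\sigma_n(\theta-\eta(\Lambda+C))$. For small $\eta$ these are incompatible.
\end{proof}

\begin{proposition}\label{zero}
For every $v\in\cX_0$, one has $G(\cdot\,;\cdot,0)=0$.
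\end{proposition}

\begin{proof}
Let $\gamma$ be the supremum of $G(\zeta;\tau,0)/\tau$ over all $v\in\cX_0$, $\zeta$ and $\tau$. It is finite by \eqref{lag}. Suppose $\gamma>0$. We will choose $\Lambda>\gamma$ large and then $\sigma\in(0,\frac12)$ small. Put $\eta=\gamma\sigma/(2\Lambda)\le\sigma$. No constant $C$ below depends on $\Lambda$ or $\sigma$.

By \eqref{Gtr}, there is a normalized $v\in\cX_0$ with $G(0;1,0)\ge\gamma-\eta$. Let $\Xi$ be as in Proposition \ref{conv}, with $t_0=-1$, $T=2$ and $\delta=\eta$. By \eqref{lag} and \eqref{g1},
\[
\Xi(1)\ge\gamma-C\eta,\qquad \Xi(2)\le2\gamma+C\eta .
\]
To estimate $\Xi(\sigma)$, let $\zeta=(w,\sigma-1)$. By \eqref{lag},
\[
G(\zeta;\sigma,\eta)-\eta\omega(w)\le G(\zeta;\sigma,0)+\eta\bigl(E(\zeta,\sigma)-\omega(w)+C\bigr).
\]
If $E(\zeta,\sigma)-\omega(w)\le-\Lambda$, the right side is at most $\gamma\sigma-\eta(\Lambda-C)$.

Suppose instead that $E(\zeta,\sigma)-\omega(w)>-\Lambda$. By \eqref{mono} and \eqref{g1}, $E(\zeta,\sigma)\le C\ell(w)$. So $|w|$ is bounded in terms of $\Lambda$, and $E(\zeta,\sigma)\ge E(\zeta,1)-\Lambda'$, with $\Lambda'$ depending only on $\Lambda$. For $\sigma$ small, Lemma \ref{ascent} gives $G(\zeta;\sigma,0)\le\gamma\sigma/2$. The right side is then at most $\gamma\sigma/2+C\eta=\gamma\sigma-\eta(\Lambda-C)$.

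Thus $\Xi(\sigma)\le\gamma\sigma-\eta(\Lambda-C)$. By Proposition \ref{conv},
\[
\gamma-C\eta\le\Xi(1)\le\frac{\Xi(\sigma)+(1-\sigma)\Xi(2)}{2-\sigma}+C\eta\le\gamma-\eta\Bigl(\frac\Lambda2-C\Bigr).
\]
This is false for large $\Lambda$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{liou}]
Increasing $K$, we may assume that $v$ is normalized. Let $\mathcal G(T)=\sup_\zeta G(\zeta;T,0)$. Then
\begin{equation}\label{sublin}
\mathcal G(T)=o(T)\qquad\text{as }T\to\infty .
\end{equation}
Otherwise, normalizing at suitable $(\zeta_n,T_n)$ and using Lemma \ref{growth}, we would obtain a member of $\cX_0$ with a positive gap, contrary to Proposition \ref{zero}.

Fix $t_0\in\R$ and $T\ge2+|t_0|$. Let $\Xi$ be as in Proposition \ref{conv}, with $\delta=\eta$. Constants may now depend on $T$ and $v$, but not on $\eta$. By \eqref{lag} and \eqref{g1}, $\Xi(T)\le\mathcal G(T)+C\eta$.

We next bound $\Xi$ near $0$. For $\zeta=(w,t_0+\tau)$, use the vertex $\zeta_0=(w,t_0)$, for which $c(\zeta_0,\zeta)=0$. Let $\zeta'$ be a maximizer for $F(\zeta_0,\tau+\eta)$. By Lemma \ref{FG}(ii), $c(\zeta_0,\zeta')\le C\ell(w)^2$. As $\tau\to0$ with $\eta$ fixed, $c(\zeta,\zeta')\le(1+o(1))c(\zeta_0,\zeta')$, uniformly in $w$. So \eqref{cross} gives
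\[
G(\zeta;\tau,\eta)\le\ov(\zeta')-c(\zeta_0,\zeta')-\uv(\zeta)\le o(1)\ell(w)^2+C\eta\,\ell(w).
\]
Hence $\limsup_{\tau\to0}\Xi(\tau)\le C\eta$. By Proposition \ref{conv},
\[
\Xi(\tau)\le\tau\,\mathcal G(T)/T+C\eta,\qquad 0<\tau<T.
\]

Let $t=t_0+\tau$, and use \eqref{jensen} with the two points $w\pm w'$ and equal weights. Let $\eta\to0$, using $\ov\ge\uv$ and the lower semicontinuity of $\uv$. Then let $T\to\infty$, using \eqref{sublin}. We obtain
\[
\tfrac12\bigl[\uv(w+w',t)+\uv(w-w',t)\bigr]-\uv(w,t)\le\tfrac12\Gamma(t_0,t)^{-1}[w'].
\]
This holds for every $t_0<t$, and the right side tends to zero as $t_0\to-\infty$. Being locally bounded and midpoint concave, $\uv(\cdot,t)$ is concave. By reversal, $\ov(\cdot,t)$ is convex.

For $0<t'-t\le1$, the function $\ov(\cdot,t')-\uv(\cdot,t)$ is convex. By \eqref{cross} with $w'=w$, it is bounded above by a multiple of $\ell$, so it is constant. It follows that all the functions $\ov(\cdot,t)$ and $\uv(\cdot,t)$ are affine, with a common slope. By \eqref{g2}, they do not depend on $z$. Write $\ov=\overline b(t)+\langle p,y\rangle$ and $\uv=\underline b(t)+\langle p,y\rangle$. By Lemma \ref{FG}(i) and reversal, $\overline b$ is convex and $\underline b$ is concave. Both are therefore continuous, and \eqref{cross} gives $\overline b\le\underline b$. So they coincide and are affine.
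\end{proof}

\section{Concluding remarks}\label{s5}

\subsection{The Engel group}

Lemma \ref{blow} used two facts: isometric lines are straight, and the distance is differentiable along them. The Engel group has isometric lines that are not straight \cite{AS}, and its distance is not differentiable along the abnormal line \cite{LPS}. The function in Theorem \ref{engel} is built from a nested family of such curved lines, of all sizes, accumulating on the abnormal lines.

\begin{proof}[Proof of Theorem \ref{engel}]
The cubic is strictly increasing in $\varphi$, so the real root is unique and continuous. It is smooth off $\Sigma=\{x_1=x_4=0\}$, where $D=x_1^2+\varphi^2>0$. Implicit differentiation gives $\partial_1\varphi=-2x_1\varphi/D$ and $\partial_4\varphi=-4/D$. Hence
\begin{equation}\label{Xu}
X_1u=-\frac{2x_1\varphi}{x_1^2+\varphi^2},\qquad X_2u=\frac{\varphi^2-x_1^2}{x_1^2+\varphi^2}.
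\end{equation}
So $|Xu|=1$ off $\Sigma$, and there $\Delta_\infty u=\frac12\sum_iX_iu\,X_i|Xu|^2=0$.

At a point of $\Sigma$, the function $u$ is constant along the integral curve of $X_1$, and affine with slope $1$ along that of $X_2$. A test function $\psi$ touching $u$ there has $X\psi=(0,1)$, and so $\Delta_\infty\psi=X_2X_2\psi$. This is nonnegative if $\psi$ touches from above, and nonpositive if it touches from below. Thus $u$ is infinity-harmonic.

An integral curve of a constant combination of $X_1$ and $X_2$ either lies in $\Sigma$ or meets it at most once. So $u$ is $1$-Lipschitz along such curves, and hence everywhere. Along the horizontal vector field \eqref{Xu}, we have $\dot x_1=-2x_1\varphi/D$ and $\dot\varphi=2x_1^2/D$, so $D$ is constant. Its integral curves are therefore complete. Together with the $X_2$-lines in $\Sigma$, they provide through each point a complete curve of unit speed on which $u$ increases at unit rate. Such a curve leaves every bounded open set in both directions. So the Lipschitz constant of $u$ on the boundary of any nonempty such set is $1$, and $u$ is absolutely minimizing.

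The function $u$ is homogeneous of degree one, and $u(0,0,0,x_4)=-(12x_4)^{1/3}$. It is therefore not differentiable at $0$. Translations in $x_2$ and $x_3$ preserve $X_1$ and $X_2$, and change $u$ by a constant, so the same is true at every point of $\Sigma$. Since $(x_1,\varphi)$ takes all small values near such a point, \eqref{Xu} takes all values on the unit circle.

Finally, consider a Carnot group of rank two. If the step is at most two, it is $\R^2$ or the first Heisenberg group, and Theorem \ref{main} applies. Otherwise, take the quotient by all layers above the third and by a hyperplane of the third. The map $\xi\mapsto[\xi,[X_1,X_2]]$ on the first layer then has a one-dimensional kernel. Choosing an orthonormal basis with $X_2$ in this kernel identifies the quotient with the Engel group. The pullback of $u$ is infinity-harmonic by the argument above. It is homogeneous of degree one and not linear, hence not differentiable at the identity.
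\end{proof}

\subsection{Open problems}

Theorem \ref{main} does not identify the best exponent. Aronsson's example shows that it is at most $1/3$ for the Euclidean norm, in $\R^m$ and in the Heisenberg groups. We do not know whether $1/3$ is attained, even in $\R^3$.

Our proof needs the limit control system to be linear with a quadratic cost. This is where the smoothness of the norm and condition \eqref{M} enter. Two cases are thus left open: norms that are merely differentiable, in dimension $m\ge3$, and groups of step two that do not satisfy \eqref{M}.

\end{document}
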